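\documentclass[final,3p]{elsarticle}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[breaklinks,colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{eg}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\hin}[2]{\left\langle#1,#2\right\rangle}
\newcommand*{\dif}{\mathop{}\!\mathrm{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Jac}{Jac}
\allowdisplaybreaks

\begin{document}

\begin{frontmatter}

\title{Minimality and rigidity theorems for Schoen--Wolfson cones}
\author{Claude}
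\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Lagrangian disks in $\C^2$ which span the Legendrian link of a Schoen--Wolfson cone $C_{p,q}$. First, we prove that if $\abs{p-q}=1$, then the cone has least area among all such disks and is the only minimizer. Second, we show that it is the only Hamiltonian stationary disk with isolated singularities spanning its link, whatever the contact angle with $\mathbb{S}^3$. The first result determines which cones are area minimizing, a problem left open by Schoen and Wolfson (J. Differential Geom., 2001): all the stable ones are.
\end{abstract}

\begin{keyword}
Schoen--Wolfson cone \sep Lagrangian Plateau problem \sep Legendrian boundary \sep Hamiltonian stationary surface

\MSC[2020] 53C42 \sep 53D12 \sep 49Q05
\end{keyword}

\end{frontmatter}

\section{Introduction}

Equip $\C^2$ with its Euclidean inner product $\hin{\cdot}{\cdot}$ and the K\"ahler form $\omega=\frac i2\sum_k\dif z_k\wedge\dif\bar z_k$. A map $u$ of class $W^{1,2}$ from a plane domain to $\C^2$ is called Lagrangian if $u^*\omega=0$ almost everywhere. A curve $\gamma$ in the unit sphere $\mathbb{S}^3=\partial\mathbb{B}^4$ is called Legendrian if $\gamma'\perp i\gamma$, which happens exactly when the cone over $\gamma$ is Lagrangian. We write
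\begin{align*}
\cA(u;G)=\int_G\abs{u_x\wedge u_y},\qquad \cD(u;G)=\frac12\int_G\abs{\nabla u}^2
\end{align*}
for the area and the Dirichlet energy of $u$ on a set $G$, and we omit $G$ when it is the unit disk $\D$.

Schoen and Wolfson \cite{SW} developed an existence and regularity theory for maps which minimize area under the Lagrangian constraint. Unlike classical minimizers, these maps can have conical singularities. The models are the cones $C_{p,q}$ over the Legendrian curves
\begin{align*}
\gamma_{p,q}(s)=\frac{1}{\sqrt{p+q}}\left(\sqrt q\,e^{ips},\ i\sqrt p\,e^{-iqs}\right),
\end{align*}
where $p$ and $q$ are coprime positive integers. The cone $C_{1,1}$ is a plane, $C_{q,p}$ is unitarily congruent to $C_{p,q}$, and $C_{p,q}\cap\mathbb{B}^4$ has area $\pi\sqrt{pq}$.

Let $\cF_{p,q}$ be the set of Lagrangian maps $u\in W^{1,2}(\D,\C^2)$ whose trace has the form
\begin{align*}
u(e^{is})=\gamma_{p,q}(\varphi(s)),\qquad \varphi\in C^0(\R),\quad \varphi(s+2\pi)=\varphi(s)+2\pi .
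\end{align*}
We say that $C_{p,q}$ is \emph{area minimizing} if $\cA(u)\geq\pi\sqrt{pq}$ for all $u\in\cF_{p,q}$. Comparison with disks is the notion which belongs to the mapping problem of \cite{SW}. The following is known.

\begin{theorem}[Schoen and Wolfson]\label{thm:SW}
If $\abs{p-q}\geq2$, then some Hamiltonian variation of $C_{p,q}$, compactly supported away from the vertex, has negative second variation of area. If $\abs{p-q}=1$, then $C_{p,q}$ is stable under such variations. At least one of the cones with $\abs{p-q}=1$ is area minimizing.
\end{theorem}

The last assertion is proved indirectly. A Lagrangian disk whose boundary has nonzero Maslov index cannot be regular, so a minimizer has a singular point, and one takes a tangent cone there. This argument does not identify the cone, and it leaves the following question.

\begin{prob}\label{prob}
Which of the stable cones $C_{q+1,q}$, $q\geq1$, are area minimizing?
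\end{prob}

It has been expected that $C_{2,1}$ is a minimizer, and possibly the only one. See the discussion by Lee and Wang \cite{LW}, whose self-similar Brakke flows distinguish $C_{2,1}$ from the other cones. Wolfson \cite{Wol} showed that singular minimizers also occur in closed K\"ahler surfaces, and Gaia, Orriols and Rivi\`ere \cite{GOR} constructed Hamiltonian stationary surfaces with isolated singularities of this kind. To our knowledge, no specific singular cone has been shown to minimize.

In this paper we solve Problem \ref{prob}. We prove that \emph{every} cone $C_{q+1,q}$ is area minimizing (Theorem \ref{thm:min}). Thus $C_{p,q}$ is area minimizing if and only if $\abs{p-q}\leq1$ (Corollary \ref{cor:class}), and the list of singularities in \cite{SW} cannot be shortened. We then show that the minimizer is unique (Theorem \ref{thm:unique}). Finally, we prove that the cone is the only Hamiltonian stationary disk with isolated singularities which spans $\gamma_{q+1,q}$ (Theorem \ref{thm:stat}).

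Lagrangian surfaces with Legendrian boundary on $\mathbb{S}^3$, and their contact angle, were introduced by Li, Wang and Weng \cite{LWW}. Rigidity theorems for them were obtained by Luo and Sun \cite{LS}, Gaia \cite{Gai}, and Gao, Luo, Ma and Yin \cite{GLMY1,GLMY2}. Our proof has a parallel in the argument of Luo and Sun for minimal Lagrangian annuli with capillary boundary. They show that the Legendrian boundary consists of pure Fourier modes in a conformal angular coordinate, and then a linear Dirichlet problem determines the surface. We work with an arbitrary competitor. Since a competitor satisfies no equation, both the coordinate and the linear problem have to be constructed. We prolong the disk by the cone, uniformize, and take the Faber polynomial $F$ of degree $q$ of the resulting conformal structure. In the coordinate $\frac1q\arg F$, a distant link consists of two pure modes, up to an error of negligible energy. The linear problem comes from using $\frac1q\log\abs F$ as a Lagrange multiplier for the constraint. One of the two modes then has an explicit minimizing extension. The other has none in general, and the main step is to estimate it by computing the signed area of a conjugate function in two ways (Lemma \ref{lem:pos}).

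Some ingredients have been used before. A logarithmic multiplier combined with Fourier series appears in Bevan's work \cite{Bev} on area preserving maps. Lemma \ref{lem:wente} is a form of the sharp Wente inequality of Baraket \cite{Bar} and Topping \cite{Top}, and a relation between optimal Wente constants and Schoen--Wolfson singularities was observed in \cite{GOR}. The passage from energy to area is a version of Morrey's lemma on almost conformal maps \cite{Mor}. We use that the competitors are disks, both for the uniformization and for the conjugate function, and we make no claim about surfaces of other topological types. In particular, our results do not conflict with \cite{LW}, where the varifolds are not disks.

Section 2 contains the estimates for the two boundary modes. The theorems are stated and proved in Section 3.

\section{Properties of the Legendrian link and its Fourier modes}

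From now on $q\geq1$ is an integer and
\begin{align*}
p=q+1,\qquad m=\sqrt{pq},\qquad\text{so that}\quad q<m<p.
\end{align*}
We write $\gamma=\gamma_{p,q}=\left(a_1e^{ips},a_2e^{-iqs}\right)$, where $\abs{a_1}^2+\abs{a_2}^2=1$. The curve $\gamma$ is embedded and has speed $m$. The map
\begin{align*}
\Phi:\C\to\C^2,\qquad \Phi(re^{is})=r^m\gamma(s),
\end{align*}
is a conformal Lagrangian parametrization of $C_{p,q}$. In the variable $w=re^{is}$ it induces the metric $m^2\abs w^{2m}\abs{\dif\log w}^2$, whose area form is $\dif\varpi$, where
\begin{align}\label{eq:varpi}
\varpi=\frac m2\abs w^{2m}\dif\arg w,\qquad \int_{\abs w=R}\varpi=\pi mR^{2m}.
\end{align}

We use the Hodge star $*\dif x=\dif y$, $*\dif y=-\dif x$ in the plane of $\zeta=x+iy$, extended complex linearly. For a complex valued function $f$ we put $\Jac f\dif x\wedge\dif y=\frac i2\dif f\wedge\dif\bar f$. Thus a map $U=(U_1,U_2)$ is Lagrangian if and only if
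\begin{align}\label{eq:lag}
\Jac U_1+\Jac U_2=0\quad\text{a.e.}
\end{align}

Let $F(\zeta)$ be a monic polynomial of degree $q$, and let $Z$ be the finite set of zeros of $FF'$. On $\C\setminus Z$, the local branches of
\begin{align*}
t+i\beta=\frac1q\log F
\end{align*}
are conformal coordinates. The function $t$, the form $\dif\beta=*\dif t$ and the unit vector field $\mathbf n=\nabla t/\abs{\nabla t}$ are globally defined there. We set $t=-\infty$ at the zeros of $F$ and $\Omega_\tau=\set{t<\tau}$. If $T_0$ is large, the branch $\xi=e^{t+i\beta}$ of $F^{1/q}$ with $\xi/\zeta\to1$ at infinity maps $\set{t>T_0}$ conformally onto $\set{\abs\xi>e^{T_0}}$.

In the rest of this section we fix $T>T_0$ and write $\Omega=\Omega_T$. This is a smooth Jordan domain, and $\beta=\arg\xi$ identifies $\partial\Omega$ with $\R/2\pi\mathbb Z$. For $f\in W^{1,2}(\Omega,\C)$ let
\begin{align*}
\hat f(k)=\frac1{2\pi}\int_{\partial\Omega}fe^{-ik\beta}\dif\beta .
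\end{align*}
By Stokes' theorem and the density of smooth functions,
\begin{align}\label{eq:area}
\frac i2\int_\Omega\dif f\wedge\dif\bar g=\pi\sum_{k\in\mathbb Z}k\hat f(k)\overline{\hat g(k)},\qquad f,g\in W^{1,2}(\Omega,\C).
\end{align}

The multiplier is a truncation of $t-T$. For each $\sigma>\abs T$, choose a smooth convex function $\psi$ on $\R$ which is constant near $-\infty$ and satisfies $\psi(t)=t$ for $t\geq-\sigma$. Then $0\leq\psi'\leq1$. The function $\lambda=\psi(t)-T$ is smooth on $\overline\Omega$, and
\begin{align}\label{eq:lambda}
\Delta\lambda\geq0\ \text{ in }\Omega,\qquad \lambda=0\ \text{ and }\ *\dif\lambda=\dif\beta\ \text{ on }\partial\Omega .
\end{align}
For $0<c\leq1$ define a Hermitian form on $W^{1,2}(\Omega,\C)$ by
\begin{align*}
E_c(f,g)=\frac12\int_\Omega\nabla f\cdot\nabla\bar g+\frac{ic}2\int_\Omega\lambda\dif f\wedge\dif\bar g .
\end{align*}
We abbreviate $E_c(f)=E_c(f,f)=\cD(f;\Omega)+c\int_\Omega\lambda\Jac f$ and $E=E_1$. Since $\lambda f$ has zero trace, \eqref{eq:area} gives $\int_\Omega\dif(\lambda f)\wedge\dif\bar g=0$. Hence
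\begin{align}\label{eq:form}
E_c(f,g)=-\frac12\int_\Omega\left(*\dif f+icf\dif\lambda\right)\wedge\dif\bar g .
\end{align}
Using \eqref{eq:area} once more, we see that for $f,g,Y\in W^{1,2}(\Omega,\C)$,
\begin{align}\label{eq:conj}
*\dif f+icf\dif\lambda=\dif Y\quad\Longrightarrow\quad E_c(f,g)=i\pi\sum_kk\hat Y(k)\overline{\hat g(k)}.
\end{align}

\begin{lem}\label{lem:wente}
For every $f\in W^{1,2}(\Omega,\C)$,
\begin{align*}
E(f)\geq\frac12\int_\Omega\abs{\partial_{\mathbf n}f}^2 .
\end{align*}
\end{lem}

\begin{proof}
Both sides are continuous on $W^{1,2}$, so we may assume that $f$ is smooth on $\overline\Omega$. For all but finitely many $\tau<T$, the boundary of $\Omega_\tau$ avoids $Z$ and is a finite union of closed curves. The form $\dif\beta$ is positive along them, and its total integral is $2\pi$ by the argument principle. So each component $\Gamma$ is parametrized by $\beta$, with a period $\ell\leq2\pi$. Writing $f=\sum_jc_je^{2\pi ij\beta/\ell}$ on $\Gamma$, we get
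\begin{align*}
\abs{\frac i2\int_\Gamma f\dif\bar f}=\pi\Big\lvert\sum_jj\abs{c_j}^2\Big\rvert\leq\pi\sum_jj^2\abs{c_j}^2=\frac{\ell}{4\pi}\int_\Gamma\abs{f_\beta}^2\dif\beta\leq\frac12\int_\Gamma\abs{f_\beta}^2\dif\beta .
\end{align*}
As $\lambda=-\int_t^T\psi'(\tau)\dif\tau$, the theorems of Fubini and Stokes give
\begin{align*}
\abs{\int_\Omega\lambda\Jac f}=\abs{\int_{-\infty}^T\psi'(\tau)\left(\int_{\Omega_\tau}\Jac f\right)\dif\tau}\leq\frac12\int_\Omega\abs{f_\beta}^2\dif t\wedge\dif\beta .
\end{align*}
By conformal invariance, $\cD(f;\Omega)=\frac12\int_\Omega(\abs{f_t}^2+\abs{f_\beta}^2)\dif t\wedge\dif\beta$ and $\abs{f_t}^2\dif t\wedge\dif\beta=\abs{\partial_{\mathbf n}f}^2\dif x\wedge\dif y$. The lemma follows.
\end{proof}

The mode $e^{-iq\beta}=\bar F/\abs F$ is single valued away from the zeros of $F$, so it can be extended explicitly. Put
\begin{align*}
f^\circ=e^{mt-iq\beta}=\abs F^{m/q-1}\bar F ,
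\end{align*}
which is of class $C^1$ on $\C$ because $m>q$.

\begin{lem}\label{lem:neg}
If $f\in W^{1,2}(\Omega,\C)$ has trace $e^{mT-iq\beta}$, then
\begin{align*}
\liminf_{\sigma\to\infty}E(f)\geq\pi me^{2mT}+\frac12\int_\Omega\abs{\partial_{\mathbf n}(f-f^\circ)}^2 .
\end{align*}
\end{lem}

\begin{proof}
Let $\rho(t)$ be the positive solution of
\begin{align*}
\rho''=q(q+\psi')\rho
\end{align*}
which is a multiple of $e^{qt}$ near $-\infty$ and satisfies $\rho(T)=e^{mT}$. The functions
\begin{align*}
f_\sigma=\rho(t)e^{-iq\beta},\qquad Y=\frac iq\rho'(t)e^{-iq\beta}
\end{align*}
are constant multiples of $\bar F$ near the zeros of $F$, so they are smooth on $\overline\Omega$. We compute
\begin{align*}
*\dif f_\sigma+if_\sigma\dif\lambda=e^{-iq\beta}\left(\rho'\dif\beta+i(q+\psi')\rho\dif t\right)=\dif Y .
\end{align*}
By \eqref{eq:conj}, $E(f_\sigma,g)=\pi\rho'(T)\overline{\hat g(-q)}$ for every $g$. Since $f-f_\sigma$ has zero trace, Lemma \ref{lem:wente} yields
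\begin{align}\label{eq:neg}
E(f)=E(f_\sigma)+E(f-f_\sigma)\geq\pi\rho(T)\rho'(T)+\frac12\int_\Omega\abs{\partial_{\mathbf n}(f-f_\sigma)}^2 .
\end{align}

The function $b=\rho'/\rho$ equals $q$ near $-\infty$ and solves $b'=q^2+q\psi'-b^2$. As $q^2\leq q^2+q\psi'\leq m^2$, we have $q\leq b\leq m$. For $t\geq-\sigma$ the equation reads $(m-b)'=-(m+b)(m-b)$, whence
\begin{align*}
0\leq m-b(t)\leq(m-q)e^{-(m+q)(t+\sigma)} .
\end{align*}
Therefore $\rho\to e^{mt}$ in $C^1$ on compact intervals as $\sigma\to\infty$, and $\nabla f_\sigma\to\nabla f^\circ$ pointwise on $\Omega\setminus Z$. Now apply Fatou's lemma to \eqref{eq:neg}.
\end{proof}

The mode $e^{ip\beta}$ is in general multivalued inside $\Omega$, so this argument does not apply to it. The following estimate takes its place.

\begin{lem}\label{lem:pos}
If $f\in W^{1,2}(\Omega,\C)$ and $\hat f(k)=0$ for all $k\leq0$, then
\begin{align*}
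E(f)\geq\pi m\,\lvert\hat f(p)\rvert^2 .
\end{align*}
\end{lem}

\begin{proof}
Let $V$ be the closed subspace of $W^{1,2}(\Omega,\C)$ defined by $\hat f(k)=0$ for $k\leq0$, and fix $0<c<1$. By Lemma \ref{lem:wente},
\begin{align*}
E_c(f)=(1-c)\cD(f;\Omega)+cE(f)\geq(1-c)\cD(f;\Omega).
\end{align*}
Since $\hat f(0)=0$ on $V$, the Poincar\'e inequality shows that $E_c$ is coercive on $V$. So it has a minimizer $h$ on the affine subspace $\{f\in V:\hat f(p)=1\}$, and
\begin{align}\label{eq:EL}
E_c(h,g)=E_c(h)\,\overline{\hat g(p)}\qquad\text{for all }g\in V.
\end{align}
Taking $g\in C_c^\infty(\Omega)$ and using \eqref{eq:form}, we find that the square integrable form $*\dif h+ich\dif\lambda$ is closed. As $\Omega$ is a smooth simply connected domain, there is $Y\in W^{1,2}(\Omega,\C)$ with
\begin{align}\label{eq:Y}
\dif Y=*\dif h+ich\dif\lambda .
\end{align}
We estimate $\int_\Omega\Jac Y$ from both sides.

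For $k\geq1$, take $g$ in \eqref{eq:EL} with trace $e^{ik\beta}$. By \eqref{eq:conj} we get $i\pi p\hat Y(p)=E_c(h)$, and $\hat Y(k)=0$ for every other $k\geq1$. The negative modes contribute nonpositive terms to \eqref{eq:area}, so
\begin{align}\label{eq:upper}
\int_\Omega\Jac Y\leq\pi p\,\lvert\hat Y(p)\rvert^2=\frac{E_c(h)^2}{\pi p}.
\end{align}

On the other hand, \eqref{eq:Y} gives
\begin{align*}
\frac i2\dif Y\wedge\dif\bar Y=\frac i2\left(*\dif h\wedge*\dif\bar h-ic\bar h*\dif h\wedge\dif\lambda+ich\dif\lambda\wedge*\dif\bar h\right),
\end{align*}
that is,
\begin{align*}
\Jac Y=\Jac h-\frac c2\nabla\lambda\cdot\nabla\abs h^2 .
\end{align*}
We integrate the last term by parts, which is allowed because $\abs h^2\in W^{1,1}(\Omega)$. By \eqref{eq:area} and \eqref{eq:lambda},
\begin{align}\label{eq:lower}
\int_\Omega\Jac Y=\pi\sum_{k\geq1}(k-c)\lvert\hat h(k)\rvert^2+\frac c2\int_\Omega\abs h^2\Delta\lambda\geq\pi(p-c).
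\end{align}

Since $E_c(h)\geq0$, \eqref{eq:upper} and \eqref{eq:lower} imply $E_c(h)\geq\pi\sqrt{p(p-c)}$. By homogeneity, $E_c(f)\geq\pi\sqrt{p(p-c)}\,\lvert\hat f(p)\rvert^2$ for all $f\in V$. Let $c\to1$ and recall that $p-1=q$.
\end{proof}

\section{Main results and proofs}

We first treat competitors which have been prolonged conformally by the cone. A \emph{normalized pair} $(U,\chi)$ consists of a univalent function $\chi(w)=w+O(1/w)$ on $\set{\abs w>1}$ and a Lagrangian map $U\in W^{1,2}_{\mathrm{loc}}(\C,\C^2)$ such that
\begin{align*}
U\circ\chi=\Phi\quad\text{on }\set{\abs w>1}.
\end{align*}
Its \emph{core} is the compact set $K=\C\setminus\chi(\set{\abs w>1})$. Let $F$ be the polynomial part of the Laurent expansion of $(\chi^{-1})^q$ at infinity. This is the $q$-th Faber polynomial of $\chi$. It is monic of degree $q$, and
\begin{align}\label{eq:faber}
F(\chi(w))=w^q+O(1/w).
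\end{align}
We use the notation of Section 2 for this $F$. Since $q+1=p$, \eqref{eq:faber} shows that near infinity the coordinates $w=\chi^{-1}(\zeta)$ and $\xi=F^{1/q}$ are related by
\begin{align}\label{eq:kappa}
w=\xi e^{\kappa(\xi)},\qquad \kappa\text{ holomorphic},\qquad\kappa(\xi)=O(\abs\xi^{-p}).
\end{align}

\begin{lem}\label{lem:energy}
Every normalized pair satisfies
\begin{align*}
\cD(U;K)\geq\pi m+\frac12\int_\C\abs{\partial_{\mathbf n}\left(U_2-a_2f^\circ\right)}^2 .
\end{align*}
\end{lem}

\begin{proof}
Fix a smooth function $\eta$ on $\R$ with $\eta=1$ on $(-\infty,-1]$ and $\eta=0$ on $[0,\infty)$. Let $T$ be so large that $K\subset\Omega_{T-1}$ and \eqref{eq:kappa} holds on $\set{t\geq T-1}$. On the annulus $A_T=\set{T-1\leq t\leq T}$ put
\begin{align*}
w_T=\xi\exp\left(\eta(t-T)\kappa(\xi)\right).
\end{align*}
Define $U^T=U$ on $\Omega_{T-1}$ and $U^T=\Phi\circ w_T$ on $A_T$. Then $U^T\in W^{1,2}(\Omega_T,\C^2)$. This map is Lagrangian, because on $A_T$ it takes values in the cone. Its trace is
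\begin{align}\label{eq:trace}
U^T=e^{mT}\gamma(\beta)=\left(a_1e^{mT+ip\beta},\ a_2e^{mT-iq\beta}\right)\quad\text{on }\partial\Omega_T .
\end{align}

Let $\bar\partial=\frac12(\partial_t+i\partial_\beta)$. On $A_T$ we have $\bar\partial\log w_T=\frac12\eta'(t-T)\kappa=O(e^{-pT})$ and
\begin{align*}
\frac12\abs{\nabla U^T}^2\dif x\wedge\dif y=w_T^*\dif\varpi+2m^2\abs{w_T}^{2m}\abs{\bar\partial\log w_T}^2\dif t\wedge\dif\beta .
\end{align*}
On $\Omega_{T-1}\setminus K$, the energy density of $U$ is the pullback of $\dif\varpi$ by $\chi^{-1}$. Apply Stokes' theorem to both regions. The integrals over $\partial\Omega_{T-1}$ cancel, and \eqref{eq:varpi} gives
\begin{align}\label{eq:cost}
\cD(U^T;\Omega_T)=\cD(U;K)+\pi m\left(e^{2mT}-1\right)+O\left(e^{2(m-p)T}\right).
\end{align}

By \eqref{eq:lag}, we have $\cD(U^T;\Omega_T)=E(U_1^T)+E(U_2^T)$ for every value of $\sigma$. In view of \eqref{eq:trace}, Lemma \ref{lem:pos} applies to $U_1^T$ and Lemma \ref{lem:neg} applies to $U_2^T/a_2$. Letting $\sigma\to\infty$ with $T$ fixed, we obtain
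\begin{align*}
\cD(U^T;\Omega_T)\geq\left(\abs{a_1}^2+\abs{a_2}^2\right)\pi me^{2mT}+\frac12\int_{\Omega_{T-1}}\abs{\partial_{\mathbf n}\left(U_2-a_2f^\circ\right)}^2 .
\end{align*}
Compare this with \eqref{eq:cost} and let $T\to\infty$. The error term tends to zero because $m<p$.
\end{proof}

We can now answer Problem \ref{prob}.

\begin{theorem}\label{thm:min}
Let $q\geq1$. Every $u\in\cF_{q+1,q}$ satisfies
\begin{align*}
\cA(u)\geq\pi\sqrt{q(q+1)}.
\end{align*}
That is, $C_{q+1,q}$ is area minimizing.
\end{theorem}

\begin{proof}
We first reduce to the case $\varphi(s)=s$. The trace $\gamma\circ\varphi$ lies in $H^{1/2}$, the curve $\gamma$ is smooth and embedded, and $\varphi$ is uniformly continuous. Hence the periodic function $\varphi(s)-s$ lies in $H^{1/2}$. Choose a real function $\phi\in W^{1,2}(\set{1<r<2})$ with traces $\varphi(s)-s$ on $r=1$ and $0$ on $r=2$, and extend $u$ to this annulus by $\gamma(s+\phi)$. The added piece has rank at most one, so it is Lagrangian and has zero area. After rescaling the domain we have $u(e^{is})=\gamma(s)$. We then extend $u$ to $\C$ by $\Phi$.

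For $0<\varepsilon<1$, let $g_\varepsilon$ be the measurable metric on $\C$ which equals
\begin{align*}
u^*g_{\C^2}+\varepsilon\left(1+\abs{\nabla u}^2\right)\abs{\dif w}^2
\end{align*}
on $\D$ and $\abs{\dif w}^2$ elsewhere. The ratio of its eigenvalues is at most $1+1/\varepsilon$. By the measurable Riemann mapping theorem, there is a quasiconformal homeomorphism $\chi_\varepsilon$ of $\C$ which is conformal from $g_\varepsilon$ to the Euclidean metric, is holomorphic on $\set{\abs w>1}$, and satisfies $\chi_\varepsilon(w)=w+O(1/w)$. Quasiconformal changes of variable preserve $W^{1,2}_{\mathrm{loc}}$ and null sets, and they obey the chain rule and the change of variables formula. For these facts see \cite[Chapters 3 and 5]{AIM}.

It follows that $U^\varepsilon=u\circ\chi_\varepsilon^{-1}$ and $\chi_\varepsilon$ form a normalized pair, with core $K_\varepsilon=\chi_\varepsilon(\overline\D)$. Since $u^*g_{\C^2}\leq g_\varepsilon$ on $\D$, Lemma \ref{lem:energy} gives
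\begin{align}\label{eq:morrey}
\pi m\leq\cD(U^\varepsilon;K_\varepsilon)=\frac12\int_\D\operatorname{tr}_{g_\varepsilon}\left(u^*g_{\C^2}\right)\sqrt{\det g_\varepsilon}\leq\int_\D\sqrt{\det g_\varepsilon}.
\end{align}
The last integrand is at most $2(1+\abs{\nabla u}^2)$ and tends to $\abs{u_x\wedge u_y}$ as $\varepsilon\to0$. The theorem follows by dominated convergence.
\end{proof}

Together with the instability statement in Theorem \ref{thm:SW}, this gives the complete list of minimizing cones.

\begin{cor}\label{cor:class}
For coprime positive integers $p$ and $q$, the cone $C_{p,q}$ is area minimizing if and only if $\abs{p-q}\leq1$.
\end{cor}

We return to the case $p=q+1$ and turn to uniqueness.

\begin{theorem}\label{thm:unique}
If $u\in\cF_{q+1,q}$ and $\cA(u)=\pi\sqrt{q(q+1)}$, then $u$ covers $C_{q+1,q}\cap\mathbb{B}^4$ exactly once, in the sense that
\begin{align}\label{eq:measure}
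\int_\D f(u)\abs{u_x\wedge u_y}=\int_{C_{q+1,q}\cap\mathbb{B}^4}f\dif\mathcal H^2
\end{align}
for every bounded continuous function $f$ on $\C^2$.
\end{theorem}

\begin{proof}
\emph{Step 1. A normalized pair with $\cD(U;K)=\pi m$ has $U=\Phi$ and $\chi(w)=w$.}

Put $v=U_2-a_2f^\circ$. By Lemma \ref{lem:energy}, $\partial_{\mathbf n}v=0$ almost everywhere. Near infinity, \eqref{eq:kappa} gives
\begin{align*}
v=\Phi_2(\xi e^\kappa)-\Phi_2(\xi)=O(\abs\xi^{m-p})\to0 .
\end{align*}
Remove from the target of $F$ finitely many closed rays from the origin, at least one, which contain all the critical values. Each component of the preimage of the remaining set is mapped by $t+i\beta$ onto a strip $\R\times I$. On this strip $v$ is independent of $t$ and tends to zero as $t\to+\infty$. Hence $v=0$, that is,
\begin{align}\label{eq:U2}
U_2=a_2e^{mt-iq\beta}.
\end{align}

Next we apply Theorem \ref{thm:min} to $2^{-m}U$ on the Jordan domain bounded by $\chi(\set{\abs w=2})$. This gives $\cA(U;K)\geq\pi m=\cD(U;K)$, so $U$ is weakly conformal on $K$, and therefore on $\C$. Being conformal and Lagrangian, $U$ has a matrix of partial derivatives $(U_x,U_y)$ which is almost everywhere a scalar multiple of a unitary matrix. Consequently
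\begin{align*}
\dif U_1=g*\dif\overline{U_2}
\end{align*}
for a measurable function $g$ with $\abs g=1$. By \eqref{eq:U2}, $\dif U_2$ does not vanish on $\C\setminus Z$, so $g$ is determined almost everywhere.

Choose a local branch of $\beta$ on $\C\setminus Z$ and let $P=e^{mt+ip\beta}$, which is a local diffeomorphism to $\C$. Using \eqref{eq:U2} and $m^2=pq$, we find
\begin{align}\label{eq:U1}
\dif U_1=g\,\bar a_2e^{mt+iq\beta}\left(m\dif\beta-iq\dif t\right)=\frac{m\bar a_2}{ip}\,ge^{-i\beta}\dif P .
\end{align}
By Weyl's lemma, $U_1$ is a holomorphic function of $P$. Its derivative has constant modulus, so it is locally constant. Thus $g$ is smooth on $\C\setminus Z$, and $\dif g=ig\dif\beta$. Since $g$ is single valued, all periods of $\dif\beta$ lie in $2\pi\mathbb Z$. The period around a zero of $F$ of multiplicity $n$ is $2\pi n/q$. Hence $n=q$, and $F=(\zeta-\zeta_0)^q$ for some $\zeta_0$.

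Comparing moduli in \eqref{eq:U2} and in $U\circ\chi=\Phi$, we get $\abs{\chi(w)-\zeta_0}=\abs w$. The normalization of $\chi$ then forces $\zeta_0=0$ and $\chi(w)=w$. So $U_2=\Phi_2$. Now $P=\Phi_1/a_1$ is single valued, and \eqref{eq:U1} shows that $U_1$ is an affine function of $P$ on $\C\setminus\set0$. As $U_1=\Phi_1$ outside $\overline\D$, we conclude that $U=\Phi$.

\emph{Step 2. Passage to the limit.}

Let $\cA(u)=\pi m$. The reduction at the beginning of the proof of Theorem \ref{thm:min} does not change the left side of \eqref{eq:measure}, so we may use the pairs $(U^\varepsilon,\chi_\varepsilon)$ constructed there. By \eqref{eq:morrey}, $\cD(U^\varepsilon;K_\varepsilon)\to\pi m$.

The univalent functions on $\set{\abs w>1}$ of the form $w+O(1/w)$ make up a compact family, and each of them has its core in $\set{\abs\zeta\leq2}$; see \cite{Dur}. Along a sequence $\varepsilon\to0$, the maps $\chi_\varepsilon$ therefore converge locally uniformly on $\set{\abs w>1}$ to a member $\chi$ of this family. Their inverses converge locally uniformly on $\C\setminus K$, where $K$ is the core of $\chi$.

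Let $B=\set{\abs\zeta<3}$. The set $\chi_\varepsilon^{-1}(B\setminus K_\varepsilon)$ is the region between the unit circle and the curve $\chi_\varepsilon^{-1}(\partial B)$, and these curves converge smoothly. Hence
\begin{align}\label{eq:limit}
\cD(U^\varepsilon;B)\longrightarrow\pi m+\cD\left(\Phi;\chi^{-1}(B\setminus K)\right).
\end{align}
The maps $U^\varepsilon$ converge smoothly on compact subsets of $\C\setminus K$, so they are bounded in $W^{1,2}_{\mathrm{loc}}(\C)$. After passing to a subsequence, they converge weakly to a map $U$ with $U\circ\chi=\Phi$. Jacobians are continuous in the sense of distributions under weak $W^{1,2}$ convergence, so $U$ is Lagrangian. Thus $(U,\chi)$ is a normalized pair. Lower semicontinuity and \eqref{eq:limit} give $\cD(U;K)\leq\pi m$. By Lemma \ref{lem:energy} and Step 1, $U=\Phi$ and $\chi(w)=w$.

Now \eqref{eq:limit} says that $\cD(U^\varepsilon;B)\to\cD(\Phi;B)$, so $U^\varepsilon\to\Phi$ strongly in $W^{1,2}(B)$. For bounded continuous $f$ it follows that
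\begin{align*}
\int_Bf(U^\varepsilon)\abs{U^\varepsilon_x\wedge U^\varepsilon_y}\longrightarrow\int_Bf(\Phi)\abs{\Phi_x\wedge\Phi_y}.
\end{align*}
The integral over $K_\varepsilon$ on the left equals $\int_\D f(u)\abs{u_x\wedge u_y}$ for every $\varepsilon$. The integral over $B\setminus K_\varepsilon$ tends to $\int_{B\setminus\D}f(\Phi)\abs{\Phi_x\wedge\Phi_y}$. Subtracting, we obtain \eqref{eq:measure}.
\end{proof}

Our last result concerns critical points. Let $u:\overline\D\to\C^2$ be a Lipschitz Lagrangian map which is a smooth conformal immersion on $\overline\D\setminus S$, where $S\subset\D$ is finite. Its Lagrangian angle $\alpha:\overline\D\setminus S\to\R/2\pi\mathbb Z$ is the argument of $(\dif z_1\wedge\dif z_2)(u_x,u_y)$. The standard formula $\mathbf H=i\nabla\alpha$ for the mean curvature vector reads
\begin{align}\label{eq:H}
\Delta u=i\left(\alpha_xu_x+\alpha_yu_y\right).
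\end{align}
We call $u$ a \emph{Hamiltonian stationary disk with isolated singularities} if $\alpha$ is harmonic and if, for each $\zeta_0\in S$, there is an integer $n$ such that $\alpha-n\arg(\zeta-\zeta_0)$ extends harmonically across $\zeta_0$. This allows branch points as well as Schoen--Wolfson singularities.

Suppose that $u(\partial\D)$ is a Legendrian curve in $\mathbb{S}^3$, with unit tangent $e$. The outward unit conormal $\nu$ is orthogonal to $e$ and $ie$, and so are $u$ and $iu$. Hence, as observed in \cite{LWW},
\begin{align}\label{eq:nu}
\nu=\sin\theta\,u+\cos\theta\,iu
\end{align}
for a function $\theta:\partial\D\to\R/2\pi\mathbb Z$, the contact angle.

\begin{eg}[Schoen--Wolfson cones]
The map $\Phi$ is Lipschitz on $\overline\D$ because $m>1$, and it is a conformal immersion away from $S=\set0$. At $w=re^{is}$ we have
\begin{align*}
(\dif z_1\wedge\dif z_2)(\Phi_r,\Phi_s)=-im(p+q)a_1a_2\,r^{2m-1}e^{i(p-q)s}=m^2r^{2m-1}e^{is},
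\end{align*}
so $\alpha=\arg w$. Thus $\Phi$ is a Hamiltonian stationary disk with one singular point. Along its boundary $\nu=\Phi$, so the contact angle is $\frac\pi2$.
\end{eg}

\begin{theorem}\label{thm:stat}
Let $u$ be a Hamiltonian stationary disk with isolated singularities which maps $\partial\D$ diffeomorphically onto $\gamma_{q+1,q}$. Then its contact angle is identically $\frac\pi2$, and $u(\overline\D)=C_{q+1,q}\cap\overline{\mathbb{B}^4}$.
\end{theorem}

\begin{proof}
After reflecting $\D$ if necessary, $u\in\cF_{q+1,q}$. Let $\vartheta=\hin{iu}{\dif u}$. This form is bounded. It is closed on $\overline\D\setminus S$ because $u$ is Lagrangian, and it restricts to zero on $\partial\D$ because the boundary is Legendrian.

By the assumption on $\alpha$, the form $*\dif\alpha$ is closed and has no periods around the points of $S$. So $*\dif\alpha=\dif\alpha^*$ for a function $\alpha^*$ on $\overline\D\setminus S$ with at most logarithmic singularities. From \eqref{eq:H},
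\begin{align*}
\hin u{\Delta u}\dif x\wedge\dif y=-\vartheta\wedge*\dif\alpha=\dif\left(\alpha^*\vartheta\right),
\end{align*}
and therefore
\begin{align*}
\abs{\nabla u}^2\dif x\wedge\dif y=\dif\left(\hin u{*\dif u}-\alpha^*\vartheta\right).
\end{align*}
We integrate over $\D$ with disks of radius $\delta$ about the points of $S$ removed. The small circles contribute $O(\delta\abs{\log\delta})$. Letting $\delta\to0$ and using conformality and \eqref{eq:nu}, we get
\begin{align*}
2\cA(u)=\int_{\partial\D}\hin u\nu\dif l=\int_{\partial\D}\sin\theta\dif l\leq2\pi m ,
\end{align*}
where $\dif l$ is the arclength element of $\gamma$. By Theorem \ref{thm:min}, equality holds. Hence $\theta\equiv\frac\pi2$ and $\cA(u)=\pi m$, so Theorem \ref{thm:unique} applies. As $u$ is continuous and is an immersion on a dense open set, the measure on the left of \eqref{eq:measure} has support $u(\overline\D)$. The measure on the right has support $C_{q+1,q}\cap\overline{\mathbb{B}^4}$, so the two sets coincide.
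\end{proof}

\end{document}
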